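\documentclass{amsart}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}{Claim}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\dist}{dist}

\title{Classification of long cosmetic fillings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Two Dehn fillings of a 3-manifold $M$ are called \emph{cosmetic} if they give homeomorphic manifolds, with either orientation.
We classify the cosmetic fillings on the hyperbolic blocks of $M$ whenever the normalized length of one of them exceeds a constant independent of $M$.
They are exactly those induced by symmetries of exteriors of geodesic links in $M$.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{multi-slope} $s$ on a compact, orientable 3-manifold $M$ is a choice of slope on each of one or more boundary tori.
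It determines a \emph{Dehn filling} $M(s)$.
Two fillings are \emph{purely} (resp.\ \emph{chirally}) \emph{cosmetic} if there is an orientation-preserving (resp.\ reversing) homeomorphism between them.
The cosmetic surgery conjecture predicts that there are no purely cosmetic pairs when $\partial M$ is one incompressible torus; see \cite{Gordon} and \cite[Problem 1.81A]{Kirby}.
Behind it lies a broader question: for what reasons can two fillings of $M$ be homeomorphic?
We answer this question for all fillings longer than a universal constant.

A \emph{hyperbolic block} of $M$ is a piece of the torus decomposition whose interior is hyperbolic of finite volume.
The \emph{normalized length} $L(s)$ of a slope on such a block is its length on the cusp torus, rescaled to have area one.
For a multi-slope $s=(s_j)$, set $L(s)^{-2}=\sum_j L(s_j)^{-2}$.

\begin{theorem}\label{MainThm}
There is a universal constant $L_0$ with the following property.
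Let $M$ be a compact, connected, orientable, irreducible 3-manifold bounded by incompressible tori.
Let $s$ and $s'$ be multi-slopes on boundary tori lying in hyperbolic blocks, with $L(s)\ge L_0$, and let $h:M(s)\to M(s')$ be a homeomorphism.
Then there exist a possibly empty link $\Lambda$ of closed geodesics in the hyperbolic blocks of $M$, with meridians $m$, and a self-homeomorphism $\varphi$ of the exterior of $\Lambda$ in $M$, such that
\[
\varphi(s\cup m)=s'\cup m
\]
and $h$ is isotopic to the extension of $\varphi$ over the filling solid tori.
\end{theorem}

Conversely, every such $\varphi$ extends to a homeomorphism $M(s)\to M(s')$, so this is a classification.
For fillings on one torus, it takes the following form.

\begin{theorem}\label{OneThm}
In Theorem~\ref{MainThm}, suppose that $s$ and $s'$ are distinct slopes on one torus $T$.
Then $\Lambda$ and $\varphi$ can be chosen so that the following hold, where $k-1$ is the number of components of $\Lambda$.
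\begin{enumerate}
\item The map $\varphi$ cyclically permutes $T$ and the $k-1$ tori around $\Lambda$, and $\varphi^k(s)=s'$.
On $H_1(T)$, the map $\varphi^k$ is a reflection if $h$ reverses orientation and $k$ is odd.
Otherwise it is a rotation of order $3$, $4$, or $6$.
\item Each component of $\Lambda$ has length between $L(s)^{-2}$ and $26L(s)^{-2}$.
\item If $\partial M=T$, then $h$ reverses orientation.
\end{enumerate}
\end{theorem}

By (2), if the hyperbolic blocks have no geodesic with length in this one range, then $h$ comes from a self-homeomorphism of $M$.
In particular, all but finitely many cosmetic pairs on $T$, pure or chiral, come from self-homeomorphisms of $M$, however many boundary tori $M$ has.
By (3), if $\partial M=T$, then purely cosmetic slopes have normalized length less than $L_0$.
Any two such slopes have distance less than $L_0^2$, and so they give distinct points of the projective line modulo a prime $p>L_0^2$.
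Thus their number is bounded independently of $M$.

We remark that some hypothesis on length is needed.
The slopes $1/0$ and $1/n$ on one component of the Whitehead link both give solid tori, but for $n\ge4$ no element of finite order in $SL_2(\mathbb Z)$ relates them.
We do not prove the cosmetic surgery conjecture itself: our argument says nothing about pairs of short slopes or about tori in Seifert blocks.
We have not computed $L_0$.

Ichihara \cite{Ichihara} showed that a manifold bounded by one incompressible torus has finitely many purely cosmetic pairs.
For hyperbolic $M$, Futer, Purcell, and Schleimer \cite[Theorem~7.29]{FPS22}, making an argument of \cite{BHW} effective, obtained the conclusion of Theorem~\ref{MainThm} with $\Lambda=\emptyset$ above a threshold that depends on the systole of $M$.
Ren \cite[Theorems~1.4 and~1.5]{Ren} then constructed arbitrarily long cosmetic pairs that come from no symmetry of $M$.
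Hence $\Lambda$ cannot be omitted from a statement with a universal threshold.
For hyperbolic $M$, the configuration in Theorem~\ref{OneThm}(1) is precisely \cite[Construction~2.1]{Ren}.
Ren speculated that most cosmetic fillings arise in this way, and Theorem~\ref{OneThm} proves this outside a universally bounded number of slopes.
Part (3) extends the observation in \cite[Proposition~2.2]{Ren} that the construction gives no purely cosmetic pair on a one-cusped manifold.

Floer homology gives results of a different kind, for special manifolds but without any hypothesis on length.
See \cite{DLM} and the proof announced in \cite{OpenAI} for knots in $S^3$, and \cite{Lee} for fillings with finite fundamental group.

Our proof follows the core of a filling solid torus under repeated applications of $h^{-1}$, as in the treatment of pseudo-similar vertices of graphs in \cite{GK}.
This gives a sequence of short geodesics in which consecutive lengths are close.
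The number of steps has no universal bound, so the lengths might slowly grow until the geodesics can no longer be followed.
The main new ingredient, Proposition~\ref{PropKey}, rules this out by bounding the \emph{sum} of the relative changes of length over all short geodesics.
It refines the exponential decay argument of Brock and Bromberg \cite{BB} by means of an Agmon-type weight and a packing inequality for Margulis tubes.

\section{Proof}

In what follows, $C$ and $c$ denote positive universal constants, which may change from line to line.
Closed geodesics are primitive and unoriented.
We identify a hyperbolic block with its interior, and a manifold with the complement of the cores in any of its fillings.

We use the deformation theory of Hodgson and Kerckhoff in the following form.

\begin{theorem}[\cite{HK98, HK05, HK08}]\label{HK}
There are universal constants $c_0,C_0>0$ as follows.
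Let $H$ be an orientable hyperbolic 3-manifold of finite volume, and let $s$ be a multi-slope with $L=L(s)$.
For $0<\theta\le\min\{2\pi,c_0L\}$, there is a smooth family of hyperbolic cone metrics $g_\theta$ on $H(s)$, with cone angle $\theta$ along the cores, which converges to the complete metric $g_0$ of $H$ as $\theta\to0$.
It has the following properties, where $\lambda$ is the total length of the cores in $g_\theta$.
\begin{enumerate}
\item We have
\[
\frac{\theta}{2L^2}\le\lambda\le\frac{2\theta}{L^2},
\qquad
\frac{\theta^2}{8L^2}\le\vol(g_0)-\vol(g_\theta)\le\frac{\theta^2}{2L^2}.
\]
\item The tubes of radius $r$ about the cores are embedded and disjoint as long as their total boundary area $\theta\lambda\sinh r\cosh r$ is at most $c_0$.
\item For such $r$ with $r\ge1$, let $X$ be the complement of the open tubes.
On $X$, the tensor $\theta\,\partial_\theta g_\theta$ is the sum of a Lie derivative of $g_\theta$ and $2\eta$, where $\eta$ is a symmetric, traceless $TX$-valued $1$-form satisfying
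\[
D^*\eta=0,\qquad D^*D\eta+\eta=0,\qquad
\int_X\bigl(|\eta|^2+|D\eta|^2\bigr)\le C_0\,\theta\lambda\, e^{-2r}.
\]
Here $D$ is the exterior covariant derivative.
\end{enumerate}
\end{theorem}

For the existence of the family and for (1) and (2), see \cite[Sections~4--6]{HK05} and \cite[Theorem~1.2 and Section~5]{HK08}, with surgery coefficient $(2\pi/\theta)s$.
The inequality in (3) is the bound on the Weitzenb\"ock boundary term in \cite[Section~2]{HK05}, written for the parameter $\log\theta$ instead of $\theta^2$.
See \cite[Sections~4--6]{FPS22} for an account that allows several cores and unfilled cusps.

The following is our key proposition.
For a free homotopy class $\gamma$ in $H$, let $\ell(\gamma)$ and $\ell_s(\gamma)$ be the lengths of its geodesic representatives in $H$ and $H(s)$.

\begin{proposition}\label{PropKey}
There are universal constants $\delta,C_1>0$ and $L_1\ge2\pi/c_0$ as follows.
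Let $H$ be an orientable hyperbolic 3-manifold of finite volume, possibly disconnected, and let $L(s)\ge L_1$.
Let $\Gamma$ be a finite set of free homotopy classes in $H$.
Suppose that each is represented by a closed geodesic of length at most $\delta$, either in $H$ or in $H(s)$ away from the cores.
Then $\Gamma$ is represented by a geodesic link in $H$ and by a geodesic link in $H(s)$ away from the cores.
These links are isotopic in $H$, and
\[
\sum_{\gamma\in\Gamma}\left|\log\frac{\ell_s(\gamma)}{\ell(\gamma)}\right|\le\frac{C_1}{L(s)^2}.
\]
\end{proposition}

We first deduce the theorems from it.

\begin{proof}[Proof of Theorem~\ref{MainThm}]
Let $H$ be the disjoint union of the hyperbolic blocks of $M$, and put $L=L(s)$ and $L'=L(s')$.
Choose $L_0$ so that
\[
L_0>\frac{8\pi}{c_0},\qquad L_0\ge2L_1,\qquad
\frac{5C_1}{L_0^2}\le\log2,\qquad \frac{32\pi}{L_0^2}\le\frac\delta2 .
\]
By Theorem~\ref{HK}, $H(s)$ is hyperbolic.
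Thus $M(s)$ is irreducible, and its hyperbolic blocks are the components of $H(s)$.

We begin by showing that $s'$ is also long.
Let $n$ be the least positive integer with $\theta:=2\pi/n\le c_0L'$.
The cone metric $g'_\theta$ on $H(s')$ is a hyperbolic orbifold metric.
A manifold cover of this orbifold of finite degree $q$ maps properly onto $H(s')$ with degree $q$.
Hence $\|H(s')\|\le\vol(g'_\theta)$, where $\|\cdot\|$ is the simplicial volume, normalized to agree with hyperbolic volume.
Simplicial volume vanishes on Seifert blocks, is subadditive under gluing along tori, and is additive when the tori are incompressible; see \cite[Section~6.5]{Thurston} and \cite{Soma}.
Therefore
\[
\vol H(s)=\|M(s)\|=\|M(s')\|\le\|H(s')\|\le\vol(g'_\theta).
\]
Theorem~\ref{HK}(1), summed over the components of $H$, gives $\theta^2/(8L'^2)\le2\pi^2/L^2$.
Thus $\theta/L'\le4\pi/L<c_0/2$.
If $n\ge2$, then minimality of $n$ gives $\theta>c_0L'/2$, a contradiction.
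So $\theta=2\pi$ and $L'\ge L/2\ge L_1$.

It follows that the hyperbolic blocks of $M(s')$ are the components of $H(s')$.
We may isotope $h$ so that it restricts to an isometry $H(s)\to H(s')$.
This uses the uniqueness of the torus decomposition, Mostow--Prasad rigidity, and the fact that homotopic homeomorphisms of finite-volume hyperbolic 3-manifolds are isotopic \cite{Waldhausen, GMT}.

Let $K\subset H(s)$ and $K'\subset H(s')$ be the links of cores.
They have the same number of components, since $M(s)$ and $M(s')$ have the same number of boundary tori.
Let $\gamma$ be a closed geodesic of $H(s)$ of length at most $\delta/2$ that is not a core.
We take $\delta$ smaller than the Margulis constant, so $\gamma$ is disjoint from $K$.
By Proposition~\ref{PropKey} for $s$, its class in $H$ satisfies $\ell(\gamma)\le\delta$.
By Proposition~\ref{PropKey} for $s'$, this class is represented by a geodesic $\gamma'$ in $H(s')-K'$.
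The assignment $\gamma\mapsto\gamma'$ is injective, because distinct closed geodesics of $H(s)$ are not freely homotopic.

Now take a component $\gamma_0'$ of $K'$, and define
\[
\gamma_{i+1}=h^{-1}(\gamma_i')\qquad(i=0,1,2,\dots).
\]
We stop when $\gamma_{i+1}$ is a component of $K$ or has length greater than $\delta/2$.
The $\gamma_i$ are distinct, since $\gamma\mapsto\gamma'$ is injective and never takes the value $\gamma_0'$.
We can therefore apply Proposition~\ref{PropKey} to $\{\gamma_1,\dots,\gamma_i\}$, for both $s$ and $s'$, and obtain
\begin{equation}\label{drift}
\sum_{j=1}^{i}\left(\left|\log\frac{\ell_s(\gamma_j)}{\ell(\gamma_j)}\right|
+\left|\log\frac{\ell_{s'}(\gamma_j)}{\ell(\gamma_j)}\right|\right)
\le\frac{C_1}{L^2}+\frac{C_1}{L'^2}\le\log2 .
\end{equation}
Since $h$ is an isometry, $\gamma_{j+1}$ has length $\ell_{s'}(\gamma_j)$.
Also, $\gamma_1$ has length at most $4\pi/L'^2\le16\pi/L^2$.
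So \eqref{drift} shows that $\gamma_{i+1}$ has length at most $32\pi/L^2\le\delta/2$.
As $H(s)$ has only finitely many geodesics of length at most $\delta/2$, the sequence stops, and it stops at a component of $K$.

By injectivity again, the sequences starting from different components of $K'$ are disjoint.
Hence every component of $K$ ends exactly one of them.
Let $\Lambda_s$ be the union of all their members other than the cores, and let $\Lambda_{s'}$ be the union of the corresponding geodesics $\gamma'$.
Then
\[
h(K\cup\Lambda_s)=K'\cup\Lambda_{s'} .
\]
By Proposition~\ref{PropKey}, both $\Lambda_s$ and $\Lambda_{s'}$ are isotopic in $H$ to one geodesic link $\Lambda$ of $H$.
After composing with these isotopies, we have $h(K\cup\Lambda)=K'\cup\Lambda$.
The restriction of $h$ to the exteriors of these two links is the required map $\varphi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{OneThm}]
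In this case there is only one sequence $\gamma_1,\dots,\gamma_k$, and $\gamma_k=K$.
The length of $K$ lies between $\pi/L^2$ and $4\pi/L^2$.
By \eqref{drift}, each $\ell(\gamma_j)$ with $j<k$ is within a factor $2$ of this length.
This proves (2).

Let $N$ be the exterior of $\Lambda$ in $M$, and let $T_j\subset\partial N$ be the torus around the component corresponding to $\gamma_j$.
By construction, $\varphi$ acts by
\[
T\to T_{k-1}\to\cdots\to T_1\to T,
\]
and carries $s$ through the successive meridians to $s'$.
The complement $H-\Lambda$ of a geodesic link is hyperbolic \cite{Kojima}, so its components are the hyperbolic blocks of $N$.
On them, $\varphi$ is isotopic to an isometry.
Hence the action $A$ of $\varphi^k$ on $H_1(T)$ has finite order.
We have $A\ne\pm1$ because $s\ne s'$, and $\det A=-1$ exactly when $\varphi^k$ reverses orientation.
This proves (1).

Suppose that $\partial M=T$ and that $h$ preserves orientation.
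Then $A$ is a rotation different from $\pm1$.
Thus the quadratic form $x\mapsto x\cdot Ax$ on $H_1(T;\mathbb R)$ is definite, where the dot denotes the intersection pairing.
The map $\varphi$ preserves this pairing, commutes with $\varphi^k$, and is transitive on the components of $\partial N$.
So $x\mapsto x\cdot\varphi^k_*x$ is definite on all of $H_1(\partial N;\mathbb R)$.
However, the kernel of $H_1(\partial N;\mathbb R)\to H_1(N;\mathbb R)$ is $\varphi$-invariant, and it is isotropic of dimension $k\ge1$ by Poincar\'e--Lefschetz duality.
The form vanishes on it, a contradiction.
This proves (3).
\end{proof}

It remains to prove the key proposition.

\begin{proof}[Proof of Proposition~\ref{PropKey}]
The estimate is additive over components, and is trivial on a component with no filled cusp.
So we may assume that $H$ is connected.
Put $L=L(s)$.

Fix $\mu<1$ smaller than the Margulis constant for complete 3-manifolds with curvature in $[-4,-1/4]$.
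The \emph{thin part} is the set of points lying on an essential loop of length at most $\mu$.
Fix $a=\min\{c_0,\mu^2/16\}$.
Every point of a flat torus of area at most $a$ lies on an essential loop of length at most $\mu/2$.
The constant $\delta$ will be taken small, and then $L_1$ large.
The constants $C$ and $c$ do not depend on these two choices.

Fix $\theta\in(0,2\pi]$, and consider the metric $g_\theta$.
Let $U$ be the union of the tubes about the cores whose common radius $r_0$ satisfies
\[
\area(\partial U)=\theta\lambda\sinh r_0\cosh r_0=a,
\]
and let $X$ be the complement of its interior.
Then $e^{-2r_0}\le C\theta\lambda\le C/L^2$, so $r_0$ is as large as we wish.
Let $\eta$ be given by Theorem~\ref{HK}(3), and put $f=|\eta|^2+|D\eta|^2$.
We have
\begin{equation}\label{energy}
\int_Xf\le C(\theta\lambda)^2 .
\end{equation}

Call a closed geodesic $\gamma$ of $g_\theta$ \emph{short} if it misses the cores and has length $\ell_\gamma\le2\delta$.
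The \emph{depth} of a point in a tube is its distance from the boundary of the tube.

\begin{claim}\label{CL1}
Each short geodesic $\gamma$ is the core of an embedded tube $V_\gamma\subset X-\partial X$ whose radius $R_\gamma$ satisfies $e^{-2R_\gamma}\le C\ell_\gamma$.
These tubes are disjoint.
At depth $t\le R_\gamma-1$, the shortest essential loop in $V_\gamma$ through a given point has length between $ce^{-t}$ and $Ce^{-t}$.
\end{claim}

\begin{proof}
On $U$, the metric is $dr^2+\sinh^2r\,d\psi^2+\cosh^2r\,dz^2$.
Replace $\sinh r$ and $\cosh r$ by
\[
\tfrac12(e^r-\chi e^{-r})\quad\text{and}\quad\tfrac12(e^r+\chi e^{-r}),\qquad-\infty<r\le r_0,
\]
where $\chi$ is a fixed cutoff function of $r-r_0$, equal to $0$ for $r\le r_0-2$ and to $1$ for $r\ge r_0-1$.
Since $r_0$ is large, this gives a complete metric $\hat g$ on $H$ with curvature in $[-4,-1/4]$.
By the choice of $a$, the regions replacing $U$ lie in cusp components of the thin part of $\hat g$.

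A short geodesic $\gamma$ cannot lie entirely in $U$, because the level tori of $r$ are strictly convex.
So it meets $X$, and hence is also a geodesic of $\hat g$.
By the Margulis lemma, $\gamma$ is simple and is the core of a component $V_\gamma$ of the thin part of $\hat g$.
These components are disjoint from each other and from the cusp components.
Thus $V_\gamma$ lies in $X-\partial X$, where $\hat g$ is hyperbolic, and it is an ordinary round Margulis tube.

In the hyperbolic solid torus with the holonomy of $\gamma$, consider the torus of radius $r$ with area $\pi\ell_\gamma\sinh2r=a$.
It has an essential loop of length at most $\mu/2$.
For small $\delta$, the radius $r$ is large, so this loop is not a multiple of the meridian.
Hence $R_\gamma\ge r$, which gives $e^{-2R_\gamma}\le C\ell_\gamma$.

Finally, an isometry with complex length $l+i\tau$ moves a point at distance $r$ from its axis by the distance $b$ given by
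\[
\sinh^2(b/2)=\sinh^2(l/2)\cosh^2r+\sin^2(\tau/2)\sinh^2r .
\]
Passing from $r=R_\gamma$ to $r=R_\gamma-t\ge1$ multiplies $\sinh(b/2)$ by a factor between $e^{-t}/2$ and $2e^{-t}$.
Since the shortest loop at depth $0$ has length $\mu$, the last assertion follows.
\end{proof}

For the next three claims, assume $\theta<2\pi$, and let $\mathcal G$ be any finite set of short geodesics.
For $\gamma\in\mathcal G$, let $B_\gamma\subset V_\gamma$ be the tube of radius $1$ about $\gamma$.
Distances are measured in the cone-manifold $(H(s),g_\theta)$.
We first prove the packing inequality.

\begin{claim}\label{CL2}
Let $V$ be $U$ or one of the $B_\gamma$. Then
\[
\sum_{\gamma\in\mathcal G,\ B_\gamma\ne V}\frac{e^{-2\dist(V,B_\gamma)}}{\ell_\gamma}\le C\area(\partial V).
\]
\end{claim}

\begin{proof}
Put $d=\dist(V,\cdot)$ and $d_\gamma=\dist(V,V_\gamma)$.
We have $\dist(V,B_\gamma)=d_\gamma+R_\gamma-1$.
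By Claim~\ref{CL1}, it suffices to show that $\sum e^{-2d_\gamma}\le C\area(\partial V)$.

For $p\in\partial V$, let $\sigma_p$ be the unit speed geodesic leaving $V$ orthogonally at $p$, continued as long as it misses the cores and satisfies $d(\sigma_p(t))=t$.
Since $\theta<2\pi$, a shortest path between nonsingular points misses the cores.
So almost every point outside $V$ lies on exactly one $\sigma_p$.
If $r\ge1$ is the radius of $V$, then for every Borel set $E$ outside $V$ we have
\begin{equation}\label{coarea}
\vol(E)=\int_{\partial V}\int_{\{t\,:\,\sigma_p(t)\in E\}}J(t)\,dt\,dp,
\end{equation}
where $J(t)=\sinh(2r+2t)/\sinh2r$ lies between $e^{2t}$ and $2e^{2t}$.
We will show that the set of $p$ for which $\sigma_p$ \emph{ends} in $V_\gamma$ has area at least $ce^{-2d_\gamma}$.
These sets are disjoint for distinct $\gamma$, so this proves the claim.

Let $u$ be the depth function on $V_\gamma$, so that $d\ge d_\gamma+u$ there.
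Let $\nu:[0,R_\gamma]\to V_\gamma$ be the inward radial geodesic starting at a point of $\partial V_\gamma$ nearest to $V$.
Then $d(\nu(t))=d_\gamma+t$.
Let $S\ge10$ be a large universal number to be fixed below, and take $\delta$ so small that $R_\gamma\ge S+4$.
Until $S$ is fixed, the constants $C$ and $c$ are independent of it.
Put $\kappa=c_1e^{-S}$, where $c_1$ is a small universal constant.
Let $E$ be the ball of radius $\kappa$ about $\nu(2)$, and let $F$ be the ball of radius $1$ about $\nu(S)$.

Suppose that $\sigma_p$ passes through a point $x\in E$.
We show that it either meets $F$ or ends in $V_\gamma$.
We work in the universal cover of $V_\gamma$, which is a convex subset of $\mathbb H^3$.
We have $d(x)\le d_\gamma+\dist(\nu(0),x)$ and $u(x)\ge4-\dist(x,\nu(4))$.
Therefore
\[
d(x)-d_\gamma-u(x)\le\dist(\nu(0),x)+\dist(x,\nu(4))-4\le C\kappa^2,
\]
because the middle expression is smooth near $\nu(2)$ and attains its minimum $0$ there.
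Let $y$ be the point of $\sigma_p$ one unit before $x$.
It lies in $V_\gamma$, and
\[
u(y)\le d(y)-d_\gamma=d(x)-1-d_\gamma\le u(x)-1+C\kappa^2 .
\]
So, at some point between $y$ and $x$, the geodesic $\sigma_p$ makes an angle at most $C\kappa$ with the inward radial direction.
For the next $S+1$ units of time, its geodesic continuation stays within $C\kappa e^S$ of the radial geodesic through that point.
This radial geodesic passes within $C\kappa$ of $\nu(2)$, and the distance between two radial geodesics at equal depths does not increase with depth.
Hence, if $c_1$ is small, the continuation of $\sigma_p$ beyond $x$ reaches $F$ without leaving $V_\gamma$.
This proves the assertion.

Let $G_E$ and $G_F$ be the sets of $p$ for which $\sigma_p$ meets $E$ and $F$, respectively.
For small $c_1$, the ball $E$ is embedded by Claim~\ref{CL1}, so $\vol(E)\ge\kappa^3$.
On $E$, the function $d$ varies by at most $2\kappa$ and is at most $d_\gamma+3$.
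Thus \eqref{coarea} gives
\[
\area(G_E)\ge c\kappa^2e^{-2d_\gamma}\ge ce^{-2S}e^{-2d_\gamma}.
\]
Let $F'$ be the ball of radius $2$ about $\nu(S)$.
By Claim~\ref{CL1}, there is an essential loop of length at most $Ce^{-S}$ at $\nu(S)$.
Considering its powers, we see that a ball of radius $3$ in $\mathbb H^3$ covers each point of $F'$ at least $ce^S$ times.
Hence $\vol(F')\le Ce^{-S}$.
If $p\in G_F$, then $\sigma_p$ spends at least one unit of time in $F'$, where $d\ge d_\gamma+S-2$.
Thus \eqref{coarea} gives
\[
\area(G_F)\le Ce^{-3S}e^{-2d_\gamma}.
\]
We now fix $S$ so large that the second bound is at most half of the first.
Then $\area(G_E-G_F)\ge ce^{-2d_\gamma}$, and $\sigma_p$ ends in $V_\gamma$ for every $p\in G_E-G_F$.
\end{proof}

Next we introduce the weight.
Let $\rho(x)$ be the infimum, over paths from $U$ to $x$, of the length of the part of the path outside $\bigcup_{\gamma\in\mathcal G}B_\gamma$.
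The function $\rho$ is $1$-Lipschitz, vanishes on $U$, and takes a constant value $\rho_\gamma$ on each $B_\gamma$.

\begin{claim}\label{CL3}
We have
\[
\sum_{\gamma\in\mathcal G}\frac{e^{-2\rho_\gamma}}{\ell_\gamma}\le C
\qquad\text{and}\qquad
\sum_{\gamma\in\mathcal G}e^{2\rho_\gamma}\int_{B_\gamma}f\le\int_Xf .
\]
\end{claim}

\begin{proof}
Consider the finite complete graph whose vertices are $U$ and the $B_\gamma$, with edge lengths given by their distances.
Then $\rho_\gamma$ is the length of a shortest edge path from $U$ to $B_\gamma$.
Looking at its last edge, we see that either $\rho_\gamma=\dist(U,B_\gamma)$, or $\rho_\gamma=\rho_\beta+\dist(B_\beta,B_\gamma)$ for some $\beta\ne\gamma$.
Let $\Sigma$ be the first sum in the claim.
Since $\area(\partial B_\beta)\le C\ell_\beta$, Claim~\ref{CL2} gives
\[
\Sigma\le Ca+C\sum_{\beta\in\mathcal G}e^{-2\rho_\beta}\ell_\beta\le C+C\delta^2\,\Sigma .
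\]
For small $\delta$, this proves the first inequality.

For the second, put $\xi=*D\eta$.
The equation $D^*D\eta+\eta=0$ says that $D\xi=-{*\eta}$.
Form the real $2$-form $\eta\wedge\xi$, using the inner product on the coefficients.
Then
\[
d(\eta\wedge\xi)=D\eta\wedge\xi-\eta\wedge D\xi=f\,d\!\vol,
\qquad
|\eta\wedge\xi|\le|\eta||\xi|\le f/2 .
\]
In other words, the dual vector field $Z$ satisfies $\operatorname{div}Z=f$ and $|Z|\le f/2$.

Put $W=\exp(2\min\{\rho,\rho_{\max}\})$, where $\rho_{\max}=\max_\gamma\rho_\gamma$.
This is a bounded Lipschitz function.
It equals $1$ on $\partial X$, equals $e^{2\rho_\gamma}$ on $B_\gamma$, and satisfies $|\nabla W|\le2W$.
The field $(W-1)Z$ vanishes on $\partial X$.
Both this field and its divergence are integrable, so the unfilled cusps contribute nothing in Stokes' theorem.
We obtain
\[
\int_X(W-1)f=-\int_X\langle\nabla W,Z\rangle\le\int_{X-\bigcup B_\gamma}Wf .
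\]
Rearranging gives the second inequality.
\end{proof}

A closed geodesic persists under small changes of $\theta$, and its length varies smoothly.
We now obtain the infinitesimal form of the proposition.

\begin{claim}\label{CL4}
We have
\[
\sum_{\gamma\in\mathcal G}\left|\frac{d}{d\theta}\log\ell_\gamma\right|\le\frac{C}{L^2}.
\]
\end{claim}

\begin{proof}
A Lie derivative of the metric does not change the length of a closed geodesic to first order.
Hence $\theta\,d\ell_\gamma/d\theta=\int_\gamma\langle\eta(\dot\gamma),\dot\gamma\rangle$, and so
\[
\theta\left|\frac{d}{d\theta}\log\ell_\gamma\right|\le\max_\gamma|\eta| .
\]
The form $\eta$ satisfies the elliptic equation $(D^*D+DD^*+1)\eta=0$.
By the interior estimate, the value of $|\eta|^2$ at the center of a unit ball in $\mathbb H^3$ is at most $C$ times its integral over that ball.
A unit ball centered on a lift of $\gamma$ maps into $B_\gamma$ with multiplicity at most $3/\ell_\gamma$.
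Thus $\max_\gamma|\eta|^2\le C\ell_\gamma^{-1}\int_{B_\gamma}f$.
By the Cauchy--Schwarz inequality, Claim~\ref{CL3}, and \eqref{energy},
\[
\theta\sum_{\gamma\in\mathcal G}\left|\frac{d}{d\theta}\log\ell_\gamma\right|
\le C\Biggl(\sum_{\gamma\in\mathcal G}\frac{e^{-2\rho_\gamma}}{\ell_\gamma}\Biggr)^{1/2}
\Biggl(\sum_{\gamma\in\mathcal G}e^{2\rho_\gamma}\int_{B_\gamma}f\Biggr)^{1/2}
\le C\theta\lambda .
\]
Since $\lambda\le4\pi/L^2$, the claim follows.
\end{proof}

Finally, let $\theta$ vary over $[0,2\pi]$.
The manifolds $X$ vary continuously, and as $\theta\to0$ the tubes $U$ tend to horoball neighborhoods of the filled cusps.
Each class in $\Gamma$ is represented by a geodesic of length at most $\delta$ at one endpoint of the interval.
Follow this geodesic from that endpoint.
While its length is at most $2\delta$, it stays outside $U$ and the thin parts of the cusps, by Claim~\ref{CL1} and its proof.
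Hence it can be continued until its length reaches $2\delta$.
By Claim~\ref{CL4} for this one geodesic, its length changes by a factor of at most $e^{C/L^2}$, which is less than $2$ for large $L_1$.
So it exists and is short for every $\theta\in[0,2\pi]$.

By Claim~\ref{CL1}, and the Margulis lemma at $\theta=0$, the geodesics representing $\Gamma$ are simple and disjoint for every $\theta$.
They therefore give an isotopy of links in $H$.
Applying Claim~\ref{CL4} to all of them at once and integrating over $\theta$, we obtain the required inequality.
\end{proof}

\end{document}
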